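\documentclass{article}
\usepackage[letterpaper,margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Filter}{\textsc{Filter}}
\newcommand{\Find}{\textsc{Find}}

\title{Is Refutation Easier than Recovery?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare two basic tasks in average-case complexity: certifying that a random graph lacks some structure (refutation), and finding that structure when it has been planted (recovery). Kothari, Vempala, Wein and Xu studied both tasks for coloring and noted that they knew of no reduction in either direction. We show that refutation is at least as hard as recovery. Our reductions treat the refutation algorithm as a black box and use no hardness assumption.

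Our first result concerns coloring. Any polynomial-time algorithm that refutes $Q$-colorability of $G(m,1/2)$, even on an inverse-polynomial fraction of graphs, yields a polynomial-time algorithm that \emph{exactly} recovers a planted coloring with $\Omega(Q/\log m)$ colors on $O(m\log m)$ vertices. In particular, if recovery is hard beyond $\sqrt n$ colors then so is refutation.

Our second result applies to every monotone property, at every density. A refutation algorithm yields an estimator for any planted set that has the property robustly. At constant densities we also prove a converse with a matching constant: refutation is essentially \emph{equivalent} to recovering a worst-case planted set from random noise.

The proofs edit the planted instance, one coordinate at a time, until the refutation algorithm accepts it. Soundness forces the edits to hit the planted structure, and a potential argument shows that the weights guiding the edits cannot be spread too widely elsewhere.
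\end{abstract}

\section{Introduction}

The chromatic number of $G(n,1/2)$ is $(1+o(1))\,n/(2\log_2 n)$ with high probability~\cite{Bol88}, but known polynomial-time algorithms certify a lower bound of order only $\sqrt n$. If a $q$-coloring is planted in $G(n,1/2)$, known polynomial-time algorithms find it only for $q$ up to about $\sqrt n$. Such agreement between refutation and recovery is common. For particular algorithms it has an explanation: a certificate that is a sum-of-squares proof can often be rounded into a recovery algorithm (see~\cite{FKP19}). That explanation depends on the form of the certificate. In this paper we show that the implication holds whatever form the certificate takes.

\paragraph{Two tasks and a missing reduction.}
Kothari, Vempala, Wein and Xu~\cite{KVWX23} studied both coloring problems in the low-degree polynomial model. They gave evidence that recovery is hard for $q\gg n^{1/2}$ and, by a different argument, that refutation is hard for $q\gg n^{2/3}$. They treated the two problems separately, remarking that they knew of no formal reduction between them. For planted dense subgraph, Bresler and Jiang~\cite{BJ23} likewise obtain hardness of recovery and of refutation as two consequences of a variant of the planted clique conjecture.

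\paragraph{Why testing is not enough.}
For a single planted clique the implication is known. A refutation algorithm distinguishes the planted model from $G(n,1/2)$, and a search-to-decision reduction then finds the clique (see~\cite{HS24}). This route is closed for coloring. The edge count already distinguishes a planted $q$-coloring from $G(n,1/2)$ for all $q=o(n)$, far beyond the range where recovery appears possible. The same obstacle arises in every problem with a detection-recovery gap. A reduction must therefore use the fact that a refutation algorithm is sound on \emph{all} graphs, including those in which the edge count and every other easy statistic have been repaired.

\paragraph{Proof strategy: steering.}
We let the refutation algorithm tell us what to repair. It is convenient to complement the graph, so that the planted structure consists of edges. We read the planted instance one pair of vertices at a time and build a new graph. At each step we estimate the probability that the algorithm would refute a random completion of what we have built so far. If the next edge would raise this probability, we include it. If it would lower the probability, we assign the pair a weight that measures the harm, and delete the edge with probability proportional to that weight.

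The final graph is refuted, so many planted edges were deleted, and hence the planted edges carry a large total weight. On the other hand, each weight is fixed before the corresponding edge is read. Noise edges therefore cannot systematically lower the probability of refutation, and this bounds the Euclidean norm of the weights. So the vector of weights is correlated with the planted structure.

\paragraph{Summary of results.}
Throughout, ``w.h.p.'' means with probability $1-o(1)$, and logarithms are natural unless a base is shown.
\begin{itemize}
\item \emph{Coloring.} Exact recovery of a planted coloring reduces to refuting colorability of $G(n,1/2)$. The numbers of vertices and colors each change by a logarithmic factor, and the edge density does not change (Theorem~\ref{thm:coloring}).
\item \emph{All monotone properties.} A refutation algorithm yields an estimator whose correlation with the planted set depends only on the densities and on how robustly that set has the property (Theorem~\ref{thm:general}). This includes planted dense subgraph and sparse planted coloring.
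\item \emph{A converse.} If the planted set may be chosen in the worst case, then recovery and refutation are equivalent, up to an arbitrarily small change in density and the deletion of polylogarithmically many elements (Theorem~\ref{thm:equiv}).
\end{itemize}

\section{Results}

We identify subsets of $[N]$ with vectors in $\{0,1\}^N$. For graphs, $[N]$ indexes the pairs of vertices. Let $\mu_p$ be the distribution that includes each element independently with probability $p$. A property $\cR\subseteq\{0,1\}^N$ is \emph{monotone} if it is closed under taking supersets.

\begin{definition}[Refuter]
A \emph{refuter} for $\cR$ at density $p$ is an algorithm with outputs NO and MAYBE such that
\begin{itemize}
\item[(1)] on each input $Y\in\cR$ it outputs NO with probability at most $4^{-N}$, and
\item[(2)] on input $Y\sim\mu_p$ it outputs NO with probability at least $\gamma$.
\end{itemize}
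It is \emph{efficient} if it runs in time $\poly(N)$ and $\gamma\ge N^{-c}$ for some constant $c$.
\end{definition}

The usual definition allows no error in (1) and asks for $\gamma=1-o(1)$, so our hypothesis is weaker. In the proofs we assume that the refuter is deterministic and never outputs NO on $\cR$. To arrange this, sample $\poly(N)$ random seeds, estimate for each one the probability of NO under $\mu_p$, and keep the best. A $\gamma/2$ fraction of seeds achieve probability at least $\gamma/2$, so w.h.p.\ the chosen seed achieves at least $\gamma/4$. By a union bound, w.h.p.\ no sampled seed errs on any $Y\in\cR$. Constants below may depend on $c$.

\subsection{Coloring}

As in~\cite{KVWX23}, we pass to the complement graph, where color classes become cliques. This preserves $G(n,1/2)$ and turns $Q$-colorability into the monotone property of having a partition into at most $Q$ cliques.

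\begin{definition}[Planted coloring \cite{KVWX23}]
A sample from $\MC(n,q)$ is generated by giving $n$ vertices independent uniform labels in $[q]$. The vertices with a given label form a \emph{class}. Each class is made into a clique, and every other pair is an edge independently with probability $1/2$. \emph{Exact recovery} means finding the partition into classes w.h.p.
\end{definition}

\begin{restatable}[Refutation implies exact recovery]{theorem}{thmcoloring}\label{thm:coloring}
Suppose there is an efficient refuter for $Q(m)$-colorability of $G(m,1/2)$. Then there is a constant $C$ such that exact recovery in $\MC(n,q)$ is possible in randomized polynomial time whenever
\[ q\le \frac{Q(m)}{C\log n},\qquad\text{where } m=\left\lfloor \frac{n}{C\log n}\right\rfloor . \]
\end{restatable}

The reduction runs in polynomial time with oracle access to the refuter. It therefore applies equally to quantum algorithms and to larger running times.

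\begin{corollary}\label{cor:threshold}
Let $0<\beta'<\beta<1$ be constants. If no polynomial-time algorithm achieves exact recovery in $\MC(n,\lceil n^{\beta'}\rceil)$, then there is no efficient refuter for $\lceil n^{\beta}\rceil$-colorability of $G(n,1/2)$.
\end{corollary}

\begin{proof}
With $m$ as in the theorem, $m^{\beta}/(C\log n)\ge\lceil n^{\beta'}\rceil$ for large $n$.
\end{proof}

In~\cite{KVWX23}, recovery is conjectured to be hard for every $\beta'>1/2$, on the evidence of a low-degree lower bound. A spectral algorithm refutes $b\sqrt n$-colorability for every constant $b<1/2$. So their conjecture about recovery already determines the exponent for refutation, and the range between $n^{1/2}$ and $n^{2/3}$ needs no further assumption. This is a conditional statement about all polynomial-time algorithms. We do not address their separate conjecture about refutation by low-degree polynomials.

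\subsection{General monotone properties}

\begin{definition}[Planted set model]
Let $X\subseteq[N]$, $p\in(0,1)$ and $\lambda\in(0,1-p]$. A sample $W$ from the \emph{planted model} $(X,p,\lambda)$ includes elements independently, with probability $p+\lambda$ inside $X$ and $p$ outside $X$.
\end{definition}

The choice $\lambda=1-p$ plants all of $X$. There is no prior on $X$, and our algorithms are given neither $X$ nor $\lambda$. The density $p$ may depend on $N$, provided we can sample from $\mu_p$.

\begin{definition}[Resilience]
For monotone $\cR$, the \emph{resilience} of a set $X$ is $r(X)=\min\{|D| : X\setminus D\notin\cR\}$.
\end{definition}

\begin{restatable}[Refutation implies weak recovery]{theorem}{thmgeneral}\label{thm:general}
Suppose a monotone property $\cR$ has an efficient refuter at density $p$. There are a constant $C$ and a randomized polynomial-time algorithm with the following guarantee for all $X$ and $\lambda$. Given $W$ from the planted model $(X,p,\lambda)$, it outputs $a\in[0,1]^N$ such that w.h.p.
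\[ r(W\cap X)\ge C\,\frac{(p+\lambda)(1-p)}{\lambda}\log N
\quad\Longrightarrow\quad
\frac{\langle a,\One_X\rangle^2}{\|a\|^2\,|X|}\ \ge\ \frac1{100}\cdot\frac{p}{p+\lambda}\cdot\frac{r(W\cap X)}{\lambda|X|}. \]
\end{restatable}

The planting adds $\lambda|X|$ elements on average. So when $\lambda=O(p)$ and a constant fraction of that number must be deleted to destroy the property, the correlation is at least a constant. Here are two examples.
\begin{itemize}
\item \emph{Dense subgraphs.} Let $\lambda\le p$, and let $\lambda^2k^2$ be at least a large constant times $p\log n$. Suppose we can certify that no $k$ vertices of $G(n,p)$ span more than $(p+\lambda/2)\binom k2$ edges. If $X$ is the set of pairs inside a planted $k$-set, then $r(W\cap X)\ge\lambda|X|/3$ w.h.p. We recover $X$ with squared correlation at least $1/600$.
\item \emph{Sparse coloring.} Fix $d,q,\delta$. Suppose we can certify that every $q$-coloring of $G(n,d/n)$ has at least $\delta\, dn/(2q)$ monochromatic edges. Take complements, so that $p=1-d/n$ and $\lambda=d/n$. We recover the set of same-color pairs of a balanced planted coloring with squared correlation at least $\delta/101$. The constant vector achieves only about $1/q$.
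\end{itemize}

\begin{remark}
Theorem~\ref{thm:general} does not imply Theorem~\ref{thm:coloring}. The planted cliques have about $n^2/q$ edges, and deleting about $Q^2/q$ of them can destroy every partition into $Q$ cliques. The resulting bound on the squared correlation is only of order $(Q/n)^2$. Section~\ref{sec:coloring} avoids this loss by steering one vertex at a time.
\end{remark}

\subsection{A converse for worst-case signals}

One should not expect a converse for a fixed planted model. For coloring sparse regular graphs, there is evidence that refutation is strictly harder than recovery~\cite{BBKMW21}. However, our reduction recovers \emph{every} sufficiently resilient set, and recovery in this sense turns out to characterize refutation.

\begin{definition}[Worst-case recovery]
A property $\cR$ is \emph{$(p_0,\rho)$-recoverable} if some randomized polynomial-time algorithm does the following for every $X\in\cR$. Given $X\cup Z$ with $Z\sim\mu_{p_0}$, it outputs a set $D\subseteq X\cup Z$ that with probability at least $2/3$ satisfies
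\[ |D|\ge\log^2N\qquad\text{and}\qquad |D\setminus X|\le\rho\,|D\cap X|. \]
\end{definition}

For $p_0<p$, define
\[ \rho^*(p_0,p)=\frac{p_0(1-p)}{p-p_0}. \]
This is the ratio of noise to signal in $X\cup Z$ when $X$ is itself purely random and $X\cup Z\sim\mu_p$. Also define the monotone property $\cR^+=\{X: r(X)\ge\log^2N\}$.

\begin{restatable}[Equivalence]{theorem}{thmequiv}\label{thm:equiv}
Fix a constant $p\in(0,1)$ and a monotone property $\cR$.
\begin{itemize}
\item[(i)] If $\cR$ has an efficient refuter at density $p$, then $\cR^+$ is $(p_0,\rho)$-recoverable for all constants $p_0\in(0,p)$ and $\rho>\rho^*(p_0,p)$.
\item[(ii)] If $\cR$ is $(p_0,\rho)$-recoverable for all such constants, then $\cR$ has an efficient refuter with $\gamma=1-o(1)$ at every constant density in $(0,p)$.
\end{itemize}
\end{restatable}

\paragraph{Relation to earlier techniques.}
Turning a test into a predictor of the next bit goes back to Yao~\cite{Yao82}. Vadhan~\cite{Vad17} and Kothari and Livni~\cite{KL18} used this idea to derive learning algorithms from refutation algorithms. Their weak predictors are boosted using polynomially many additional samples, whereas we have only one instance. Anderson, Manohar and Xu~\cite{AMX26} recently proposed a common framework for search and refutation in (semi)random constraint satisfaction problems.

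Technically, the closest work is on computational concentration of measure, by Etesami, Mahloujifar and Mahmoody~\cite{EMM20}. It builds on the coin-flipping strategies of Lichtenstein, Linial and Saks~\cite{LLS89}. Their algorithm moves a \emph{random} point into an efficiently recognizable set by online edits, guided by multiplicative changes in estimated conditional probabilities. We take that idea from them, and our quadratic cost is modeled on the inequalities of Talagrand~\cite{Tal95} and Marton~\cite{Mar96}. Our input, however, is not drawn from the reference measure and can be statistically very far from it. We therefore need a guarantee for every input sequence, and a potential that keeps the conditional probabilities large enough to estimate. We then use the weights themselves as the estimator.

\section{Steering}\label{sec:steering}

In this section $\sigma^2=p(1-p)$. We use the following standard martingale bound.

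\begin{lemma}\label{lem:mart}
Let $t\in(0,1]$ and $L>0$. If $\xi_1,\dots,\xi_N$ are martingale differences with $|\xi_j|\le1$ and conditional variances $v_j$, then $\sum\xi_j\le t\sum v_j+L/t$ with probability at least $1-e^{-L}$. Consequently, if $z_j\in[0,1]$ are adapted with conditional means $m_j$, then each of
\[ \sum z_j\le(1+t)\sum m_j+L/t,\qquad \sum z_j\ge(1-t)\sum m_j-L/t \]
holds with probability at least $1-e^{-L}$.
\end{lemma}

\begin{proof}
Since $e^x\le1+x+x^2$ for $|x|\le1$, the process $\exp(t\sum\xi_j-t^2\sum v_j)$ is a supermartingale. Apply Markov's inequality. For the consequence, take $\xi_j=\pm(z_j-m_j)$, for which $v_j\le m_j$.
\end{proof}

\subsection{A prediction game}

A \emph{guide} and a \emph{player} construct $y\in\{0,1\}^N$ in $N$ rounds. In round $j$, the guide announces a weight $a_j\in[0,1]$ that depends only on $y_1,\dots,y_{j-1}$ and fresh random coins. The player then chooses $y_j$, subject to one rule:
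\begin{equation}\label{eq:rule}
y_j=1\ \text{ if }a_j=0,\qquad\qquad y_j=0\ \text{ if }a_j=1.
\end{equation}
When $0<a_j<1$ the choice is free.

\begin{lemma}[Steering]\label{lem:steer}
Let $A\subseteq\{0,1\}^N$ satisfy $\mu_p(A)\ge\gamma$, and let $\epsilon\in(0,1]$ and $L\ge1$. There is a guide that runs in time $\poly(N,1/\gamma,1/\epsilon,L)$, given a membership oracle for $A$, with the following property. Against any player, with probability at least $1-e^{-L}$, we have $y\in A$ and
\begin{equation}\label{eq:steer}
\sum_{j=1}^N a_j(y_j-p)+\epsilon\sigma^2\|a\|^2\ \ge\ -B,\qquad\text{where } B=1+\frac{1+\log(1/\gamma)}{\epsilon}.
\end{equation}
\end{lemma}

\begin{proof}
The case $N=0$ is trivial, so assume $N\ge1$. For a prefix $u$, let $\Phi(u)$ be the probability that a $\mu_p$-random completion of $u$ lies in $A$. For $x\in(0,1]$ define
\[ h(x)=x\,e^{-\gamma/x},\qquad V(x)=-\frac1\epsilon\log h(x)=\frac1\epsilon\left(\log\frac1x+\frac\gamma x\right), \]
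and set $h(0)=0$ and $V(0)=\infty$. The function $h$ is increasing, and it is convex because $h''(x)=\gamma^2x^{-3}e^{-\gamma/x}$. The function $V$ is decreasing and nonnegative. The \emph{potential} of a prefix $u$ is $V(\Phi(u))$. It starts at most $V(\gamma)=B-1$. We will show inductively that it never exceeds $\Gamma=V(\gamma)+3N$.

\medskip\noindent\emph{The guide.}
At the current prefix $u$, write $x=\Phi(u)$, $x_0=\Phi(u0)$ and $x_1=\Phi(u1)$, so that $x=px_1+(1-p)x_0$. Then $V(x)$ lies between $V(x_0)$ and $V(x_1)$, and the smaller of these is at most $\Gamma$. Let
\[ \Delta=V(x_1)-V(x_0)\in[-\infty,\infty], \]
and let $\delta$ be $\Delta$ clipped to $[-2,2]$. The value of $\delta$ is unchanged if $V$ is replaced by $\min\{V,\Gamma+2\}$. This truncated function is constant below $x_*=\gamma/(\epsilon(\Gamma+2))$, so it is Lipschitz on $[0,1]$ with constant $2/(\epsilon x_*^2)$.

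Let $\eta=1/(3N)$. By sampling polynomially many completions of $u0$ and $u1$, the guide can therefore compute $\hat\delta$ with $|\hat\delta-\delta|\le\eta$, except with probability $e^{-L}/N$. Assume that all these estimates are accurate. The guide announces $a_j$ equal to $\hat\delta$ clipped to $[0,1]$. If $b$ denotes $\Delta$ clipped to $[0,1]$, then $|a_j-b|\le\eta$.

\medskip\noindent\emph{One round.}
We claim that any $y_j$ allowed by~\eqref{eq:rule} satisfies
\begin{equation}\label{eq:round}
V(x_{y_j})-V(x)\le b\,(y_j-p)+\epsilon\sigma^2b^2+\eta.
\end{equation}
First suppose $\Delta\le0$, so that $b=0$. If $y_j=1$, the left side is at most $0$. If $y_j=0$, then $a_j>0$, so $\Delta>-\eta$, and the left side is at most $-\Delta<\eta$.

Now suppose $\Delta>0$. By convexity of $h$, and since $\Delta\ge b$,
\[ \frac{h(x)}{h(x_0)}\le1-p+pe^{-\epsilon\Delta}\le1-p+pe^{-\epsilon b}\le\exp\left(-p\epsilon b+\sigma^2\epsilon^2b^2\right). \]
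The last step applies $e^z\le1+z+z^2$ to a centered Bernoulli variable multiplied by $-\epsilon b$. Taking logarithms gives
\[ V(x_0)-V(x)\le-pb+\epsilon\sigma^2b^2, \]
which proves~\eqref{eq:round} when $y_j=0$. If $y_j=1$, then $a_j<1$, so $\Delta<1+\eta$ and hence $\Delta\le b+\eta$. Adding this to the last display proves~\eqref{eq:round}.

\medskip\noindent\emph{Summing over rounds.}
Replacing $b$ by $a_j$ in~\eqref{eq:round} shows that round $j$ raises the potential by at most
\[ a_j(y_j-p)+\epsilon\sigma^2a_j^2+3\eta. \]
This is at most $3$, which maintains the bound $\Gamma$. The final potential is thus finite, so $\Phi(y)>0$, which means $y\in A$. The final potential is also nonnegative and $3\eta N=1$, so summing over rounds gives~\eqref{eq:steer}.
\end{proof}

\subsection{Steering a planted input}

The procedure $\Filter(A,w)$ takes an input $w\in\{0,1\}^N$ and plays against the guide with $\epsilon=1/8$. When $a_j\in\{0,1\}$ it follows~\eqref{eq:rule}. Otherwise it sets $y_j=0$ with probability $(1-p)a_j$, and $y_j=w_j$ with the remaining probability. It returns $y$ and $a$. We say that $j$ is \emph{deleted} if $w_j=1$ and $y_j=0$.

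\begin{lemma}\label{lem:filter}
Let $\mu_p(A)\ge\gamma$ and $L\ge1$, and draw $w$ from the planted model $(X,p,\lambda)$. Write
\[ M=\langle a,\One_X\rangle,\qquad \kappa=(p+\lambda)(1-p),\qquad K=80\left(L+\log(1/\gamma)\right). \]
With probability at least $1-4e^{-L}$, the output of $\Filter(A,w)$ satisfies $y\in A$,
\[ \sigma^2\|a\|^2\le5\lambda M+K,\qquad\text{and}\qquad \#\{j\in X: j\text{ is deleted}\}\le5\kappa M+K. \]
\end{lemma}

\begin{proof}
Let $d_j$ indicate that $j$ is deleted. Put $S=\sigma^2\|a\|^2$ and $E=\sum_ja_jd_j$. Whenever $a_j>0$ we have $y_j=w_j-d_j$. So Lemma~\ref{lem:steer} gives $y\in A$ and
\begin{equation}\label{eq:E}
E\le\sum_ja_j(w_j-p)+S/8+B,\qquad B=9+8\log(1/\gamma).
\end{equation}
The weight $a_j$ is chosen before $w_j$ is read, so we may apply Lemma~\ref{lem:mart}. We do so three times.

First, $a_j(w_j-p)$ has conditional mean $\lambda a_j\One_X(j)$ and conditional variance at most $\sigma^2a_j^2+\lambda a_j\One_X(j)$. Taking $t=1/8$,
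\[ \sum_ja_j(w_j-p)\le\lambda M+(S+\lambda M)/8+8L. \]
Second, $a_jd_j$ has conditional mean at least $\sigma^2a_j^2$. Taking $t=1/2$ gives $S\le2E+4L$. Substituting these two bounds into~\eqref{eq:E} yields
\[ E\le\tfrac94\lambda M+18L+2B,\qquad\text{and hence}\qquad S\le\tfrac92\lambda M+40L+4B. \]

Third, if $j\in X$ and $a_j<1$, then $d_j$ has conditional mean $\kappa a_j$. Taking $t=1$, at most $2\kappa M+L$ such coordinates are deleted. At most $E$ coordinates with $a_j=1$ are deleted. Finally, $\lambda\le1-p$ implies $\lambda\le\kappa$, and $40L+4B\le K$. Both claimed inequalities follow.
\end{proof}

\section{Recovering a Planted Coloring}\label{sec:coloring}

We recall the statement to be proved.

\thmcoloring*

\subsection{Proof overview}

We try to build a refuted graph on $m$ vertices by adding vertices of the input one at a time. The row of each new vertex is passed through $\Filter$. If the resulting weights correlate poorly with the class of that vertex, then only $O(\log n)$ of its planted edges are deleted, and we accept it. If we ever accepted $m$ vertices, the graph would be refuted and yet have a partition into $O(q\log n)$ cliques, which is impossible. So for many vertices the weights correlate well with the class. For each such vertex, we use edges that the refuter has not seen to find its entire class.

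Let $T$ be the refuter, applied to complements. Write $Q=Q(m)$, and let $\gamma\ge n^{-O(1)}$ be the probability that $T$ outputs NO on $G(m,1/2)$. More precisely, $\gamma$ is a known lower bound on this probability. Every $m$-vertex graph is $m$-colorable, so $Q<m$ and therefore $m/q\ge C\log n$. The constant $C$ will be taken sufficiently large.

Fix a \emph{reference set} $R$ of $\lfloor n/2\rfloor$ vertices. Among the other vertices, fix $\ell=\lceil10\log n\rceil$ disjoint \emph{pools}, each of size $2m$. These fit when $C\ge44$. Set
\[ k=|R|/q,\qquad\theta=100\sqrt{\log n}. \]
By Chernoff bounds, the following hold w.h.p.
\begin{itemize}
\item[(a)] Each class has between $0.99k$ and $1.01k$ vertices in $R$.
\item[(b)] Each class has at most $2.02\,m/q\le k$ vertices in each pool.
\item[(c)] For each class $S$, no vertex outside $S$ has more than $0.6k$ neighbors in $S\cap R$.
\end{itemize}

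\subsection{Building a refuted graph}

We first describe an \emph{ideal run} on one pool, which is allowed to consult the classes. Section~\ref{sec:together} removes this assumption.

The run maintains a list $F=(f_1,\dots,f_i)$ of accepted vertices and a graph $Y$ on $[i]$, starting from $i=0$. Let $\Psi(Y)$ be the probability that $T$ outputs NO on a uniformly random extension of $Y$ to the vertex set $[m]$. For $y\in\{0,1\}^i$, let $(Y,y)$ denote $Y$ with an added vertex $i+1$ whose neighborhood is $y$. Put
\[ \tau=\frac{\gamma}{8m},\qquad\psi_i=\gamma-4\tau i. \]
We will maintain the invariant $\Psi(Y)\ge\psi_i$. The vertices $v$ of the pool are processed in order, as follows, stopping if $i$ reaches $m$.
\begin{enumerate}
\item Sample $\lceil(m+10\log n)/\tau^2\rceil$ random settings of the pairs not contained in $[i+1]$. Use these same samples to define an empirical estimate $\hat\Psi(Y,y)$ of $\Psi(Y,y)$ for every $y$. Let
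\[ A=\{y\in\{0,1\}^i:\hat\Psi(Y,y)\ge\psi_{i+1}+\tau\}. \]
\item Let $w_j$ indicate whether $v$ is adjacent to $f_j$ in the input graph. Run $\Filter(A,w)$ with $p=1/2$, $L=10\log n$, and $2\tau$ in place of $\gamma$, to obtain $y$ and $a$.
\item Let $M$ be the sum of $a_j$ over those $j$ for which $f_j$ is in the class of $v$. If $M>\theta\|a\|$, call $v$ \emph{heavy} and discard it. Otherwise append $v$ to $F$ and replace $Y$ by $(Y,y)$.
\end{enumerate}
Membership in $A$ can be tested with polynomially many calls to $T$.

\begin{lemma}\label{lem:heavy}
Conditioned on any labels, with probability at least $1-n^{-8}$ the ideal run finds more than $m$ heavy vertices.
\end{lemma}

\begin{proof}
Consider one step, and assume the invariant holds. By Hoeffding's inequality and a union bound over $y$, we have $|\hat\Psi(Y,y)-\Psi(Y,y)|\le\tau$ for all $y$, except with probability $n^{-10}$. Then every $y\in A$ satisfies $\Psi(Y,y)\ge\psi_{i+1}$. Also, $A$ contains every $y$ with $\Psi(Y,y)\ge\psi_i-2\tau$. The average of $\Psi(Y,y)$ over $y$ is $\Psi(Y)\ge\psi_i$, and $\Psi\le1$, so $\mu_{1/2}(A)\ge2\tau$.

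The run has not previously read any edge at $v$. Conditioned on the labels and the past, $w$ therefore follows the planted model $(X,1/2,1/2)$, where $X$ indexes the classmates of $v$ in $F$. By Lemma~\ref{lem:filter}, except with probability $4n^{-10}$ we have $y\in A$, so the invariant is preserved, and
\[ \|a\|^2\le10M+4K,\qquad\#\{j\in X:y_j=0\}\le3M+K, \]
with $K=O(\log n)$. If $v$ is accepted then $M\le\theta\|a\|$, and the first inequality gives $\|a\|\le10\theta+2\sqrt K$. The second then shows that, in the new graph, $v$ is nonadjacent to at most
\[ \Lambda=\left\lceil3\theta\left(10\theta+2\sqrt K\right)+K\right\rceil=O(\log n) \]
earlier vertices of its class. The implied constant does not depend on $C$.

Assume that none of the at most $2m$ steps fails, and suppose that $i$ reaches $m$. Then $\Psi(Y)\ge\psi_m=\gamma/2>0$, so $T$ outputs NO on $Y$. On the other hand, coloring the non-edges greedily in order of arrival splits each class into at most $\Lambda+1$ cliques of $Y$. For large $C$ we have $(\Lambda+1)q\le Q$, which contradicts the soundness of $T$. Hence fewer than $m$ of the $2m$ vertices are accepted, and the rest are heavy.
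\end{proof}

\subsection{From a heavy vertex to its class}

Write $G_{uv}=1$ if $uv$ is an edge of the input graph and $G_{uv}=-1$ otherwise. Given $v$, $F$ and $a$ from a step of the run, the procedure $\Find$ computes
\[ H=\Big\{x\in R:\sum_{j}a_jG_{f_jx}>\tfrac12\theta\|a\|\Big\},\qquad
U=\Big\{u\in R:\sum_{x\in H\setminus\{u\}}G_{vx}G_{ux}>\tfrac12k\Big\}. \]
If $|U|<0.9k$, it returns $\bot$. Otherwise it returns the set of all vertices that are equal or adjacent to every member of $U$.

\begin{lemma}\label{lem:find}
With high probability, the following holds at every step of the ideal runs on all pools. The procedure $\Find$ returns either $\bot$ or exactly the class of $v$, and it returns the class if $v$ is heavy.
\end{lemma}

\begin{proof}
Condition on labels satisfying (a) and (b), and on the ideal runs. These runs read no pair that meets $R$, so those pairs retain their original distribution. Fix one step. If $a=0$, then $v$ is not heavy and $\Find$ returns $\bot$, so assume $a\ne0$.

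For a class $S$, let $M_S=\sum_{j:f_j\in S}a_j$. If $x\in S\cap R$, then $\sum_ja_jG_{f_jx}$ has mean $M_S$. By Hoeffding's inequality, it is within $\theta\|a\|/4$ of its mean except with probability $2e^{-\theta^2/32}$. Assume this holds for all $x\in R$. There are two consequences.
\begin{itemize}
\item If $v$ is heavy, then $H$ contains all classmates of $v$ in $R$.
\item Every class $S$ that meets $H$ has $M_S>\theta\|a\|/4$. By Cauchy--Schwarz and (b), we have $\sum_SM_S^2\le k\|a\|^2$. So at most $16k/\theta^2$ classes meet $H$, and (a) gives $|H|\le17k^2/\theta^2$.
\end{itemize}

Now condition also on the pairs between $F$ and $R$, which determine $H$. Since $v\notin F$, the pairs used to define $U$ are still unexposed. For a fixed $u\in R$, the terms $G_{vx}G_{ux}$ are independent. Each equals $1$ if $u$, $v$ and $x$ are all in one class, and is a uniform sign otherwise. Their sum is within $k/4$ of its mean except with probability
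\[ 2\exp\left(-\frac{k^2}{32|H|}\right)\le2e^{-\theta^2/544}\le2n^{-18}. \]
Assume this holds for all $u\in R$. If $u$ is not a classmate of $v$, the mean is $0$, so $u\notin U$. If $u$ is a classmate and $v$ is heavy, the mean is at least $0.99k-1$, so $u\in U$.

Thus $U$ lies in the class of $v$, and $|U|\ge0.99k$ if $v$ is heavy. Whenever $|U|\ge0.9k$, property (c) shows that the returned set is exactly this class. A union bound over the at most $n$ steps completes the proof.
\end{proof}

\subsection{Putting it together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
The algorithm carries out the run on each pool, but implements step~3 by calling $\Find$. If $\Find$ returns $\bot$, the algorithm accepts $v$. If it returns a set, the algorithm records that set, computes $M$ treating it as the class of $v$, and accepts or discards $v$ accordingly. At the end, it outputs the distinct recorded sets. All of this takes polynomial time.

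Couple the algorithm to the ideal runs by using the same coins. On the event of Lemma~\ref{lem:find}, induction shows that they make the same decision at every step. So every recorded set is a class, and the class of every heavy vertex is recorded. It remains to show that w.h.p.\ every label appears on a heavy vertex in some ideal run.

Consider one pool. By Lemma~\ref{lem:heavy} and (b), w.h.p.\ its heavy vertices carry at least $q/2.02$ distinct labels. The distribution of the ideal run is invariant under permuting the labels. Hence each fixed label appears on a heavy vertex with probability at least $1/4$. The ideal runs on different pools are independent, since they depend on disjoint sets of labels, pairs and coins. So the probability that some label is missed in all pools is at most $q(3/4)^\ell=o(1)$.
\end{proof}

\section{Monotone Properties}

In this section, $A$ is the set of inputs on which the refuter outputs NO, and $L=\log N$. Thus $A\cap\cR=\emptyset$ and $\log(1/\gamma)=O(\log N)$.

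\subsection{Weak recovery}

We recall the statement to be proved.

\thmgeneral*

\begin{proof}
Run $\Filter(A,W)$ and output $a$. Use the notation of Lemma~\ref{lem:filter}, and assume its conclusions. Write $r=r(W\cap X)$. Since $K=O(\log N)$, we can choose $C$ so that the hypothesis implies $K\le\lambda r/(2\kappa)\le r/2$.

Removing the deleted elements from $W\cap X$ leaves a subset of $y$. Since $y\notin\cR$ and $\cR$ is monotone, at least $r$ elements of $X$ were deleted. Therefore $r\le5\kappa M+K$, which gives $M\ge r/(10\kappa)$. It follows that $K\le5\lambda M$, and so $\sigma^2\|a\|^2\le10\lambda M$. We conclude that
\[ \frac{M^2}{\|a\|^2}\ge\frac{\sigma^2M}{10\lambda}\ge\frac{\sigma^2r}{100\kappa\lambda}=\frac{p\,r}{100(p+\lambda)\lambda}. \qedhere \]
\end{proof}

\subsection{Equivalence with worst-case recovery}

We recall the statement to be proved.

\thmequiv*

\begin{proof}[Proof of (i)]
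Let $w$ be the indicator vector of $W=X\cup Z$, where $X\in\cR^+$. Play against the guide of Lemma~\ref{lem:steer} with a small constant $\epsilon$, choosing $y_j=w_j$ whenever the choice is free. If $w_j=1$, put $j$ into the output set $D$ with probability $a_j$.

If $j\in W\setminus D$, then $a_j<1$ and so $y_j=1$. Thus $X\setminus D\subseteq W\setminus D\subseteq y$. W.h.p.\ we have $y\notin\cR$, and hence
\[ |D\cap X|\ge r(X)\ge\log^2N. \]

Let $M_1=\sum_{j\in X}a_j$ and $M_0=\sum_{j\notin X}a_j$. Using $a_jy_j\le a_jw_j$ and $\sigma^2a_j^2\le a_j$ in~\eqref{eq:steer}, we obtain
\[ \sum_ja_j(w_j-p+\epsilon)\ge-O(\log N). \]
By Lemma~\ref{lem:mart} with $t=\epsilon$, w.h.p.\ both $\sum_{j\notin X}a_jw_j$ and $|D\setminus X|$ are at most $(1+\epsilon)p_0M_0+O(\log N)$, while $|D\cap X|\ge(1-\epsilon)M_1-O(\log N)$. The first of these three bounds gives
\[ \big(p-\epsilon-(1+\epsilon)p_0\big)M_0\le(1-p+\epsilon)M_1+O(\log N). \]
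The other two then give
\[ |D\setminus X|\le\frac{(1+\epsilon)\,p_0\,(1-p+\epsilon)}{(1-\epsilon)\big(p-\epsilon-(1+\epsilon)p_0\big)}\,|D\cap X|+O(\log N). \]
As $\epsilon\to0$, the coefficient tends to $\rho^*(p_0,p)$. Fix $\epsilon$ small enough that it is less than $\rho$. The additive term is then absorbed, because $|D\cap X|\ge\log^2N$.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix a density $p'\in(0,p)$. For a small enough constant $p_0$, we have $(1-p)/(p-p_0)<(1-p')/p'$. So we can choose $\rho$ with
\[ \rho^*(p_0,p)<\rho<\rho',\qquad\text{where }\rho'=\frac{p_0(1-p')}{p'}. \]
On input $X$, the refuter performs $2N$ independent trials. In each trial it samples $Z\sim\mu_{p_0}$ and runs the recovery algorithm on $W=X\cup Z$, obtaining $D\subseteq W$. The trial \emph{passes} if $|D|\ge\log^2N$ and $|D\cap X|\ge|D|/(1+\rho)$. The refuter outputs NO if no trial passes.

If $X\in\cR$, it outputs NO with probability at most $3^{-2N}\le4^{-N}$. Now suppose $X\sim\mu_{p'}$, and consider one trial. Conditioned on $W$, the elements of $W$ belong to $X$ independently, each with probability
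\[ \frac{p'}{p'+(1-p')p_0}=\frac1{1+\rho'}<\frac1{1+\rho}. \]
The recovery algorithm sees only $W$. So by Hoeffding's inequality, the trial passes with probability $\exp(-\Omega(\log^2N))$. A union bound over the trials shows that the output is NO w.h.p.
\end{proof}

\end{document}
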